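# THE CALDERÓN–ZYGMUND INEQUALITY FOR SUPERMINIMIZING SETS

Claude

*Autonomous unpublished manuscript*

**Abstract.** A set $F\subset\mathbb R^n$ is superminimizing, or outward minimizing, if enlarging it never lowers its perimeter. We show that the mean curvature of a smooth bounded superminimizing set controls its whole second fundamental form:
$$\int_{\partial F}|A|^p\le C(n,p)\int_{\partial F}H^p .$$
This holds for $1<p<\infty$ when $n\le 7$, and for $1<p<7$ when $n\ge8$. The range is sharp, and an inequality of weak type holds for $p=1$. No assumption is made on topology, density or smallness.

We also answer the questions on superminimizing sets raised by Ziemer and Zumbrun. Every such set agrees, up to arbitrarily small area, with one of bounded mean curvature. The maximum principle for a sub- and a superminimizing set needs no regularity hypothesis. On the other hand, tangent cones need not exist, and "foamy" superminimizers occur in all dimensions.

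## 1. Introduction

The regularity of supersolutions of linear elliptic equations is well understood. A superharmonic function may be unbounded in every ball, yet it agrees with a $C^2$ function off a set of small measure. Moreover, for compactly supported functions the Laplacian controls all second derivatives:
$$\int|D^2u|^p\le C\int|\Delta u|^p\quad(1<p<\infty),\qquad |\{|D^2u|>\lambda\}|\le \frac C\lambda\int|\Delta u|. \tag{1.1}$$

Much less is known about the supersolutions of the least area problem, the superminimizing sets. These are the solutions of parametric obstacle problems, and they underlie the weak theories of inverse mean curvature flow [HI] and mean convex flow [Wh1]. Ziemer and Zumbrun [ZZ] met them as level sets in the obstacle problem for functions of least gradient, and asked for an analysis of their regularity. They proved a one-sided density bound, and showed that in the plane such a set can be a dense union of tiny discs.

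In this paper we prove the analogue of (1.1). Let $F\subset\mathbb R^n$, $n\ge3$, be a smooth bounded superminimizing set. Let $A$ and $H\ge0$ be the second fundamental form and mean curvature of its boundary. Then
$$\int_{\partial F}|A|^p\,d\mathcal H^{n-1}\le C(n,p)\int_{\partial F}H^p\,d\mathcal H^{n-1}\qquad\text{for }\ \begin{cases}1<p<\infty,& n\le7,\\ 1<p<7,& n\ge 8,\end{cases} \tag{1.2}$$
and in all dimensions
$$\mathcal H^{n-1}(\partial F\cap\{|A|>\lambda\})\le\frac{C(n)}\lambda\int_{\partial F}H\,d\mathcal H^{n-1}. \tag{1.3}$$
Both follow from a local estimate, Theorem 6.1. That estimate applies to all superminimizing sets that are almost area-minimizing, singular or not, and in this class the range in (1.2) is sharp. One consequence is that, for $n\le7$, the Willmore energy $\int H^{n-1}$ bounds the sum of the Betti numbers of $\partial F$ linearly.

The closest earlier results are of three kinds. For area-minimizing hypersurfaces, Cheeger and Naber [CN] proved a local $L^p$ bound on $A$ for $p<7$, and Naber and Valtorta [NV] reached weak $L^7$. For $p>n-1$, Allard's theorem [Al] gives estimates near a plane of multiplicity one. For smaller $p$ the boundary need not be a graph on any definite scale. In that range Brakke [Br], Schätzle [Sc] and Menne [Me2] developed an almost everywhere theory, culminating in the $C^2$ rectifiability of integral varifolds of bounded first variation.

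Two difficulties have to be overcome. First, (1.2) contains no lower order term, so every place where $\partial F$ fails to be flat, on any scale, must be paid for by $H$. We do this by a counting argument based on Wickramasekera's regularity theorem [Wi], and this is where the exponent $7$ enters. Second, $F$ may contain arbitrarily thin plates whose two faces are joined through many holes. We cut the faces apart at a cost proportional to $\int H$, and prove a singular integral estimate on each face.

We then turn to arbitrary superminimizing sets. Theorem 7.1 shows that each agrees, up to small area, with one to which our estimates apply. In particular its reduced boundary is $C^2$ rectifiable, although its first variation may be unbounded. Theorem 7.3 removes the regularity hypothesis from the maximum principle of [ZZ]. We conclude with examples showing that no pointwise regularity can be expected.

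## 2. Preliminaries

Throughout, $n=m+1\ge3$. The letters $c,C$ denote positive constants, depending only on $n$ and on parameters that have been fixed. We write $x=(x',x_n)$ and $\pi(x)=x'$. Balls in $\mathbb R^m$ are denoted by $B'(a,r)$, and $\mathcal C(a,r)=B'(a,r)\times\mathbb R$.

For a set $F$ of locally finite perimeter, $\sigma$ is its perimeter measure, $\Sigma=\partial F$ is the support of $\sigma$, $\partial^*F$ is the reduced boundary, and $\nu$ is the exterior normal. The set $F$ is *superminimizing* in an open set $U$ if
$$P(F,U')\le P(F\cup G,U')\quad\text{whenever } G\subset\subset U'\subset\subset U.$$
It is *subminimizing* if its complement is superminimizing. Superminimality is preserved by $L^1_{loc}$ limits and by intersection with convex sets. If $B\subset\subset U$ is a ball, then $F\cap B$ is superminimizing in $\mathbb R^n$.

Taking $G=\{\varphi>t\}$ and using the co-area formula, we obtain
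$$\int\varphi\,d\sigma\le\int_{U\setminus F}|\nabla\varphi|\,dx \tag{2.1}$$
for Lipschitz $\varphi\ge0$ with compact support in $U$. For $B(x,r)\subset U$ we have
$$\sigma(B(x,r))\le Cr^m,\qquad\text{and}\qquad |B(x,r)\setminus F|\ge cr^n\ \text{ if }x\in\Sigma. \tag{2.2}$$
The second inequality is [ZZ, Proposition 6.5].

We call $F$ *tame* if each point of $U$ has a neighborhood $B$ and a constant $\Lambda$ such that $P(F,B)\le P(G,B)+\Lambda|F\Delta G|$ whenever $F\Delta G\subset\subset B$. Sets with $C^{1,1}$ boundary are tame, and so are solutions of obstacle problems with smooth obstacles. None of our estimates depends on $\Lambda$.

We recall the standard properties of tame sets, cf. [Ma]. Their tangent cones are area-minimizing. Near a point with a flat tangent cone, $\Sigma$ is a graph of class $W^{2,p}$ for every finite $p$. The remaining points form a closed set of dimension at most $n-8$. For a tame superminimizing set, $H$ is nonnegative and locally bounded, and the total first variation of $\Sigma$ is $\mu=H\sigma$. We put
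$$T(x,r)=\min_{|e|=1}r^{-m}\int_{B(x,r)}\big(1-(\nu\cdot e)^2\big)\,d\sigma,\qquad k(x,r)=r^{1-m}\mu(B(x,r)).$$

For $g\ge0$ and $q>1$, let
$$\Psi_g(\lambda)=\lambda^{-1}\int_{\{g>\lambda\}}g\,d\sigma,\qquad \Theta_q(s)=\min\{s,s^q\}.$$
Note that $\Theta_q(ts)\le t^q\Theta_q(s)$ for $t\ge1$. Summing a geometric series gives, for $L>1$,
$$\sum_{j\ge0}L^{-jq}\Psi_g(L^{-j}\lambda)\le C\int\Theta_q(g/\lambda)\,d\sigma. \tag{2.3}$$
Let $M\mu(x)=\sup_r r^{-m}\mu(B(x,r))$, with $\sigma$ and $\mu$ restricted to a fixed ball compactly contained in $U$. By (2.2) and Vitali's covering lemma,
$$\sigma(\{M\mu>\lambda\})\le C\Psi_H(c\lambda). \tag{2.4}$$

All varifolds will be $m$-dimensional and integral. Besides Allard's compactness theorem, we use his isoperimetric inequality [Al, §7]:
$$\|W\|(\{g\ge1\})^{\frac{m-1}m}\le C\int|\nabla^Wg|\,d\|W\|+C\int g\,d\|\delta W\| \tag{2.5}$$
for Lipschitz $g\ge0$ with compact support. Applied to balls, it has a familiar consequence. Suppose that $W$ has lower density at least $1/2$ at $x$, and that $\|\delta W\|(B(x,r))\le cr^{m-1}$ for all $r\le R$. Then
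$$\|W\|(B(x,r))\ge cr^m\quad\text{for }r\le R. \tag{2.6}$$

We say that $W$ is *$\tau$-close* to a hyperplane $P$ in $B(x,r)$ if
$$\Big|\int\varphi\,d\|W\|-\int_P\varphi\,d\mathcal H^m\Big|\le\tau r^m$$
for all $\varphi$ supported in $B(x,r)$ with $\operatorname{Lip}\varphi\le1/r$. The following three results will be needed. The first is the case of multiplicity one in [Br, 5.4]; see also [Me1].

**2.1 Theorem** (Brakke). *There are $\tau_0,c_0>0$ with the following property. Let $W$ be $\tau_0$-close in $B=B(0,1)$ to a hyperplane $P\ni0$, and let $h$ be the signed distance to $P$. Then there is a $1$-Lipschitz graph $\Gamma$ over $P$ such that*
$$\big|\,\|W\|-\mathcal H^m\llcorner\Gamma\,\big|(B(0,c_0))\le C\|\delta W\|(B)^{\frac m{m-1}}+C\int_B\big(|\nabla^Wh|^2+h^2\big)\,d\|W\|.$$

**2.2 Theorem** (White [Wh2]). *Suppose that $F_i\to F$ in $L^1_{loc}$, and that the varifolds of $\partial^*F_i$ converge to $V$ with locally uniformly bounded first variations. Then, up to an $\mathcal H^m$-null set, $V$ has odd multiplicity exactly on $\partial^*F$.*

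A *classical singularity* is a point near which the support of a varifold consists of three or more $C^{1,\alpha}$ hypersurfaces that meet only along their common boundary.

**2.3 Theorem** (Wickramasekera [Wi]). *Consider the stationary integral varifolds in $U$ that have stable regular part and no classical singularities. Their singular sets have dimension at most $n-8$, and are empty if $n\le7$. This class is compact under local mass bounds. Convergence in it is smooth, possibly with multiplicity, near regular points of the limit.*

## 3. Limits of Superminimizing Sets

Let $F_i$ be tame and superminimizing in open sets exhausting $U$, and suppose that $\mu_i\to0$ locally. Along a subsequence, $F_i\to F$ and the boundaries converge to a stationary integral varifold $V$. We denote the class of these limits by $\mathcal S(U)$. By a diagonal argument it is compact, and tangent cones of its members belong to $\mathcal S(\mathbb R^n)$.

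Inequality (2.1) holds with $\|V\|$ in place of $\sigma$. Also, $F$ is a union of components of $U\setminus\operatorname{spt}V$.

**3.1 Lemma.** *Let $V\in\mathcal S(U)$. At a regular point, the multiplicity of $V$ equals the number of sides of $\operatorname{spt}V$ that lie outside $F$. Moreover, $V$ satisfies the hypotheses of Theorem 2.3.*

*Proof.* Let $M$ be a component of the regular part, $\theta\ge1$ its multiplicity, and $j\in\{0,1,2\}$ the number of its sides outside $F$. Given $0\le\zeta\in C_c^\infty(M)$ and small $t\ge0$, let
$$K_t=\{x+sN:\ x\in M,\ 0\le s\le t\zeta(x),\ N\text{ a unit normal at $x$ pointing to a side outside }F\}.$$
Let $\chi$ be a cutoff function that equals $1$ near $\operatorname{spt}\zeta$ and vanishes near the rest of $\operatorname{spt}V\setminus M$. Use (2.1) with $\varphi=\chi\,(1-\operatorname{dist}(\cdot,K_t)/\varepsilon)_+$, and let $\varepsilon\to0$.

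For $t=0$ we find $\theta\le j$. By Theorem 2.2, $\theta$ is odd exactly when $j=1$, so $\theta=j$. For $t>0$ the same inequality says that displacing the $j$ copies of $M$ by $t\zeta$ does not lower their total area. Hence
$$\int_M|A|^2\zeta^2\le\int_M|\nabla\zeta|^2.$$
Passing to $|\zeta|$ gives this for $\zeta$ of either sign.

Now suppose that $V$ has a classical singularity. By the Hopf boundary lemma, the tangent cone there consists of at least three distinct half-hyperplanes. By what we have proved, each borders a wedge lying outside the limit set. At most one wedge has opening $\ge\pi$, and it borders only two half-hyperplanes. So some wedge outside the limit set has opening $\gamma<\pi$. Let $\theta_1,\theta_2$ be the multiplicities of its faces.

Let $\varphi$ in (2.1) decrease to the characteristic function of a long prism, whose cross-section is the isosceles triangle with unit legs at the tip of this wedge. Per unit measure of the edge we obtain
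$$\theta_1+\theta_2\le(\theta_1-1)+(\theta_2-1)+2\sin(\gamma/2),$$
which is false. $\square$

For $V\in\mathcal S(U)$ we define the tilt $T_V$ as before. Let $r_V(x)$ be the supremum of those $r$ for which $V$ is smooth in $B(x,r)\subset U$, with $|A|\le1/r$ there.

**3.2 Corollary.**

(i) *There is $\delta_0>0$ such that $T_V(x,r)\le\delta_0$ implies $r_V(x)\ge r/2$.*

(ii) *For each $\delta>0$ there is $D$ such that $r_V(x)\ge Dr$ implies $T_V(x,r)<\delta$.*

(iii) *If $V\in\mathcal S(\mathbb R^n)$ and $A=0$ on its regular part, then $V$ is a sum of hyperplanes with a common normal $e$. In this case each of the measures $\sigma_i\llcorner\{\pm\nu\cdot e>0\}$ converges either to zero or to one hyperplane of multiplicity one.*

*Proof.* A stationary integral varifold with zero tilt is a locally finite sum of parallel hyperplanes. So (i) follows from Theorem 2.3 by compactness.

If $V\in\mathcal S(\mathbb R^n)$ has $A=0$, then the smallness of the singular set forces $V$ to consist of whole hyperplanes that do not cross. This gives the first part of (iii), and (ii) follows by compactness.

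No slab between two of these hyperplanes lies outside $F$. Indeed, (2.1) applied to a wide cylinder in such a slab would give $\theta_1+\theta_2\le(\theta_1-1)+(\theta_2-1)$. By Lemma 3.1, if $V\neq0$, then either $V$ is the boundary of a half-space or slab $F$, or $V$ is a double hyperplane and $F$ is empty. The measures in (iii) converge to $\frac12(\|V\|\mp D_e\chi_F)$, which has the stated form in each case. $\square$

The next result shows that flatness persists for as long as the mean curvature stays small.

**3.3 Lemma.** *For each $\delta>0$ there is $\eta>0$ with the following property. Let $F$ be tame and superminimizing in $B(x,R)$. If $T(x,R)\le\eta$ and $k(x,r)\le\eta$ for all $r\le R$, then $T(x,r)\le\delta$ for all $r\le R$.*

*Proof.* We may assume $\delta\le\delta_0$. Take counterexamples with $\eta_i\to0$. Choose $r_i$ so that $T(x_i,r_i)>\delta$, while $T(x_i,r)\le\delta$ for $2r_i\le r\le R_i$. Then $r_i/R_i\to0$.

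After rescaling by $r_i$, we obtain $V\in\mathcal S(\mathbb R^n)$ with $T_V(0,r)\le\delta_0$ for all $r\ge2$. By Corollary 3.2, $V$ consists of parallel hyperplanes. Hence $T(x_i,r_i)\to0$, a contradiction. $\square$

We call an exponent $q>1$ *admissible* if $n\le7$ or $q<7$.

**3.4 Lemma.** *Let $q$ be admissible and $V\in\mathcal S(B(0,2))$. For $0<\theta<1$, the set $\bar B(0,1)\cap\{r_V\le\theta\}$ can be covered by at most $C\theta^{q-m}$ balls of radius $\theta$, where $C=C(n,q)$.*

*Proof.* For $n\le7$ the set is empty for small $\theta$, by compactness. For $n\ge8$ we use a covering argument of Almgren. Put $s=m-q$, so that $s>n-8$.

By Theorem 2.3 and compactness, there is $\theta_0>0$ with the following property. For every $V$, the set $\bar B(0,1)\cap\{r_V\le\theta_0\}$ has a finite cover by balls centered in $\bar B(0,1)$, with radii $r_j\in[\theta_0,1/4]$ and $\sum r_j^s\le1$.

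We may assume $\theta\le\theta_0$. Apply the property again, after rescaling, to each ball of radius at least $\theta/\theta_0$, and continue in this way. We end with a cover of $\bar B(0,1)\cap\{r_V\le\theta\}$ by balls with radii in $[\theta,\theta/\theta_0]$ and $\sum r_j^s\le1$. $\square$

## 4. An Estimate for a Single Sheet

This section concerns general integral varifolds. Put $\alpha=1/(2m-1)$. We first show that the quadratic tilt is of higher order than the mean height. The truncation used here is familiar from equations with measure data [BG].

**4.1 Lemma.** *Let $h$ be the signed distance to a hyperplane. Let $0\le\chi\le1$ be a $C^2$ function whose support meets $\operatorname{spt}W$ in a compact set. If*
$$\int_{\operatorname{spt}\chi}\min\{1,|h|\}\,d\|W\|+\|\delta W\|(\operatorname{spt}\chi)\le E\le1,$$
*then, with $C$ depending on $n$ and $\|\chi\|_{C^2}$,*
$$\int_{\{\chi=1\}}\big(|\nabla^Wh|^2+\min\{1,h^2\}\big)\,d\|W\|\le CE^{1+\alpha}.$$

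*Proof.* Let $0<b\le1$, and let $\psi$ be the identity function truncated at $\pm b$. The vector field $\chi\psi(h)\nabla h$ gives
$$\int_{\{|h|<b\}}\chi|\nabla^Wh|^2\le bE+\Big|\int\psi(h)\nabla^Wh\cdot\nabla\chi\Big|.$$
The part of the last integral over $\{|h|\ge1\}$ is at most $CbE$. The rest equals $\int\nabla^W\!\xi(h)\cdot\nabla\chi$, where $\xi(0)=0$ and $\xi'=\psi\,1_{(-1,1)}$. Since $|\xi(h)|\le b\min\{1,|h|\}$, the vector field $\xi(h)\nabla\chi$ shows that this too is at most $CbE$. Thus
$$\int_{\{|h|<b\}}\chi|\nabla^Wh|^2\le CbE.$$

Now apply (2.5) to $g=\chi\min\{1,(2|h|/b-1)_+\}$. The set $\operatorname{spt}\chi\cap\{|h|>b/2\}$ has measure at most $2E/b$. So the Schwarz inequality gives $\int|\nabla^Wg|\le CE/b$, and
$$\|W\|(\{\chi=1,\ |h|\ge b\})\le C(E/b)^{m/(m-1)}.$$
The integral to be estimated is therefore at most $CbE+C(E/b)^{m/(m-1)}$. Take $b=E^\alpha$. $\square$

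Now let $W$ be a varifold with bounded support in a vertical cylinder. Define a signed measure $\omega$ on the base by
$$\int\varphi\,d\omega=\delta W(\varphi(x')e_n).$$
For $z\in\mathbb R^m$ with $|z|\le1$, let $a_z$ be the Hessian of $\sqrt{1+|z|^2}$, and let $\Phi_z$ be the fundamental solution of $-\operatorname{div}(a_z\nabla\,\cdot)$. Put
$$S(a)=\sup_{r\le1}r^{-m}\|\delta W\|(\mathcal C(a,r))+\sup_{r\le1,\ |z|\le1}\Big|\int_{r<|y-a|<1}D^2\Phi_z(y-a)\,d\omega(y)\Big|.$$

Expand the kernels $D^2\Phi_z$ in spherical harmonics. They have mean zero, and their coefficients decay faster than any power, uniformly in $z$. The weak type $(1,1)$ norms of the corresponding maximal singular integrals grow only polynomially, cf. [St]. Hence
$$|\{S>\lambda\}|\le C\lambda^{-1}\,(\text{total mass of }\|\delta W\|). \tag{4.1}$$

For an affine function $\ell$ on $\mathbb R^m$, let
$$E(r,\ell)=r^{-m}\int_{\mathcal C(0,r)}\min\Big\{1,\frac{|x_n-\ell(x')|}r\Big\}\,d\|W\|+r^{1-m}\|\delta W\|(\mathcal C(0,r)).$$

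**4.2 Lemma.** *There are $K$ and $\Lambda_0>0$, depending only on $n$, with the following property. Let $W$ be a varifold in $\mathcal C(0,1)$ with bounded support, which is $\Lambda_0$-close to $\{x_n=0\}$ in $B(0,1)$. If $E(1,0)+S(0)\le\Lambda\le\Lambda_0$, then*
$$\inf_\ell E(r,\ell)\le K\Lambda r\quad\text{for all dyadic }r\le1.$$

*Proof.* The constants $C$ below do not depend on $K$, and $\Lambda_0$ is chosen after $K$. For dyadic $\rho\le1$ we construct $\ell_\rho$ such that

(a) $E(\rho,\ell_\rho)\le K\Lambda\rho$;

(b) $|\nabla\ell_\rho-\nabla\ell_{2\rho}|\le CK\Lambda\rho$ if $\rho<1$;

(c) $W$ is $\tau_0$-close to the graph of $\ell_\rho$ in the ball of radius $\rho/2$ about $(0,\ell_\rho(0))$.

Fix a dyadic $\gamma\le c_0/8$. For $\rho\ge\gamma/16$ we may take $\ell_\rho=0$, if $K$ is large. Let $r<\gamma/16$, and suppose that $\ell_\rho$ has been found for all $\rho\ge2r$. By (b), all these functions have small slope. Put $z=\nabla\ell_{2r}$.

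**Part 1.** *Approximation by one graph.* Apply Lemma 4.1 and Theorem 2.1 on the scale $\rho$. They give a $2$-Lipschitz function $u_\rho$ on $B'(0,\gamma\rho)$ with
$$\big|\,\|W\|-\mathcal H^m\llcorner\operatorname{graph}u_\rho\big|(\mathcal C(0,\gamma\rho))+\int_{B'(0,\gamma\rho)}|\nabla u_\rho-\nabla\ell_\rho|^2\le C(K\Lambda\rho)^{1+\alpha}\rho^m.$$
The part of the cylinder outside the ball of Theorem 2.1 is controlled by the term $\min\{1,h^2\}$ in Lemma 4.1.

On their common domain, $u_\rho$ and $u_{2\rho}$ therefore agree off a set of measure $C(K\Lambda\rho)^{1+\alpha}\rho^m$. In particular they differ by at most $C\rho$. Join them by a partition of unity subordinate to the annuli $\{\gamma\rho/4<|y|<\gamma\rho\}$ and the ball $B'(0,2\gamma r)$. This gives a $C$-Lipschitz function $u$ on $B'(0,\gamma/2)$. Using (b), we find for $r\le s\le\gamma/2$ that
$$\big|\,\|W\|-\mathcal H^m\llcorner\operatorname{graph}u\big|(\mathcal C(0,s))+\int_{B'(0,s)}|\nabla u-z|^2\le C(K\Lambda s)^{1+\alpha}s^m. \tag{4.2}$$
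Since $E(1,0)\le\Lambda$, it follows also that $\|u\|_{L^1}\le C\Lambda'$, where $\Lambda'=\Lambda+(K\Lambda)^{1+\alpha}$.

**Part 2.** *The linear equation.* The first variation of the graph of $u$ in the direction $\varphi e_n$ is
$$\int(1+|\nabla u|^2)^{-1/2}\,\nabla u\cdot\nabla\varphi.$$
Compare this with $\delta W(\varphi e_n)$, and expand about $z$. By (4.2),
$$-\operatorname{div}(a_z\nabla u)=\omega+\operatorname{div}f,\qquad |f|(B'(0,s))\le C(K\Lambda s)^{1+\alpha}s^m\quad(r\le s\le\gamma/2),$$
for some vector measure $f$. Restrict $\omega$ and $f$ to $B'(0,\gamma/2)$, and write
$$u=v+\Phi_z*\omega+\nabla\Phi_z*f.$$
We estimate the mean deviation of each term from an affine function on $B'(0,r)$.

The function $v$ solves the homogeneous equation, and $\|v\|_{L^1}\le C\Lambda'$. It contributes at most $C\Lambda'r^2$.

The parts of $\omega$ and $f$ in $\bar B'(0,2r)$ contribute at most
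$$Cr^{2-m}|\omega|(B'(0,4r))+Cr^{1-m}|f|(B'(0,4r))\le C\Lambda'r^2.$$

For the remaining parts we use Taylor's formula at $0$. The Hessian at $0$ of the potential of $\omega$ is at most $CS(0)$. Its third derivatives on $B'(0,r)$ are at most
$$C\int_{|y|>2r}|y|^{-m-1}\,d|\omega|\le C\Lambda/r.$$
The Hessian of the potential of $f$ on $B'(0,r)$ is at most
$$C\int_{|y|>2r}|y|^{-m-1}\,d|f|\le C(K\Lambda)^{1+\alpha}\sum_{s\le1\text{ dyadic}}s^\alpha\le C\Lambda'.$$

**Part 3.** *Conclusion.* We have found an affine $\ell_r$ such that the mean of $|u-\ell_r|$ on $B'(0,r)$ is at most $C\Lambda'r^2$. By (4.2), $E(r,\ell_r)\le C\Lambda'r$. This gives (a), provided $K\ge2C$ and $K^{1+\alpha}\Lambda_0^\alpha\le1$.

The mean of $\min\{r,|\ell_r-\ell_{2r}|\}$ on $B'(0,r)$ is then at most $CK\Lambda r^2$, which gives (b). Finally, (c) follows from (4.2) when $\Lambda_0$ is small. $\square$

Define
$$\beta(x,r)=\inf_P\ r^{-m-1}\int_{B(x,r)}\operatorname{dist}(y,P)\,d\|W\|(y),$$
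where $P$ runs over all hyperplanes. In the next result it is essential that $K_1$ does not depend on $\delta$.

**4.3 Proposition.** *There is $K_1=K_1(n)$ such that for every $\delta>0$ there is $\tau>0$ with the following property. Suppose that $W$ is $\tau$-close in $B(0,10)$ to a hyperplane through $0$, and that*
$$\beta(0,10)\le\Lambda\le\tau,\qquad\|\delta W\|(B(0,10))\le\tau\Lambda .$$
*Then*
$$\|W\|\big(\{x\in B(0,1):\ \beta(x,s)>K_1\Lambda s\text{ for some }s\le1\}\big)\le\delta.$$

*Proof.* For small $\tau$, a hyperplane that realizes $\beta(0,10)$ passes close to $0$. After a rigid motion we take it to be $\{x_n=0\}$. By Lemma 4.1,
$$\|W\|(B(0,8)\cap\{|x_n|>1\})\le C\Lambda^{1+\alpha}.$$
By slicing, there is $b\in(3,4)$ such that $W'=W\llcorner\{|x_n|<b\}$ satisfies
$$\|\delta W'\|(\mathcal C(0,4))\le\tau\Lambda+C\Lambda^{1+\alpha}.$$

Form $S$ with $W'$, and let $Z=B'(0,2)\cap\{S>\Lambda\}$. By (4.1), $|Z|\le C(\tau+\tau^\alpha)$. Lemma 4.1 and Theorem 2.1, applied in a bounded number of balls, give
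$$\|W'\|(\pi^{-1}Z)\le C|Z|+C\Lambda^{1+\alpha}.$$
This is at most $\delta$ for small $\tau$.

If $|x|<2$ and $x'\notin Z$, then Lemma 4.2 applies to $W'$ at $x'$, with $C\Lambda$ in place of $\Lambda$. It remains to note that $\beta(x,s)\le CE(s,\ell)$, where $E$ is centered at $x'$. To see this, take for $P$ the graph of $\ell$ if it meets $B(x,2s)$, and any hyperplane through $x$ otherwise. $\square$

## 5. Separation of the Sheets

In this section $F$ is tame and superminimizing in $B(0,4)$. For a small $\varepsilon>0$, we assume that
$$T(0,4)+k(0,4)\le\varepsilon, \tag{5.1}$$
and we put
$$Y=\{x\in\Sigma\cap B(0,1):\ k(x,r)\le\varepsilon\text{ for all }r\le1\}.$$

Near points of $Y$, the boundary looks like one or two sheets on every scale. The direction of $\nu$ does not distinguish the sheets, since a sheet may turn slowly through any angle. We distinguish them instead by following the normal continuously from small scales to large ones.

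**5.1 Lemma.** *For each $\tau>0$ there are $\varepsilon,\kappa,C>0$ such that (5.1) implies the following. There are disjoint closed sets $\Sigma^+,\Sigma^-\subset\Sigma$ that cover $Y$. For $x\in Y\cap\Sigma^\pm$ and $r\le\kappa$, their varifolds $W^\pm$ satisfy:*

(i) $\|\delta W^\pm\|(B(x,r))\le C\mu(B(x,2r))$;

(ii) *$\|W^\pm\|(B(x,r))\ge cr^m$, with $c=c(n)$;*

(iii) *$W^\pm$ is $\tau$-close in $B(x,r)$ to a hyperplane through $x$, and $\beta(x,r)\le\tau$.*

*Proof.* Let $\delta\le\delta_0$ be small. Let $\eta\le\delta$ be given by Lemma 3.3, and put $\varepsilon=\eta^2$.

**Part 1.** *Cutting.* Consider all balls $B(y,s)$ with $y\in\Sigma\cap\bar B(0,2)$, $s\le1$ and $k(y,s)>\eta$. By (5.1), their radii satisfy $s^{m-1}\le C\eta$. Choose disjoint balls $B(y_j,s_j)$ among them, such that the balls $B(y_j,5s_j)$ cover all the centers.

By (2.2), there is $s_j'\in(5s_j,6s_j)$ at which $s\mapsto\sigma(B(y_j,s))$ has derivative at most $Cs_j^{m-1}$. Put
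$$\Sigma_0=\Sigma\cap\bar B(0,2)\setminus\bigcup_jB(y_j,s_j').$$
In $B(0,2)$, the total first variation of $\Sigma_0$ is at most $\mu$ plus, for each $j$, a measure of mass $Cs_j^{m-1}$ on $\partial B(y_j,s_j')$. For finitely many balls this follows by using radial cutoff functions. The general case follows by lower semicontinuity.

Let $x\in Y$. Then $|x-y_j|>20s_j$ for every $j$, since otherwise $\eta\le21^{m-1}\varepsilon$. Thus $x\in\Sigma_0$. Moreover, if $B(x,r)$ meets $\bar B(y_j,s'_j)$, then $B(y_j,s_j)\subset B(x,2r)$. Summing over these $j$, we find for $r\le1/2$ that
$$\sum s_j^{m-1}\le\eta^{-1}\mu(B(x,2r))\le C\eta r^{m-1},\qquad\sigma(B(x,r)\setminus\Sigma_0)\le C\eta r^m. \tag{5.2}$$

**Part 2.** *Labelling.* Let $y\in\Sigma_0$ and $r\le1$. Lemma 3.3 and (2.6) give
$$T(y,r)\le\delta,\qquad \sigma(B(y,r))\ge cr^m.$$
By Corollary 3.2(i), the tangent cones at $y$ are flat, so $\Sigma$ is of class $C^1$ near $y$. Also, the matrix
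$$\int(1-|w-y|/r)_+\ \nu\otimes\nu\ d\sigma(w)$$
has a simple largest eigenvalue. Its eigenline makes an angle at most $C\sqrt\delta$ with the direction that realizes $T(y,r)$.

For $r=0$ we use the normal line at $y$. We then have a continuous line field on $\Sigma_0\times[0,1]$. On $\Sigma_0\times\{1\}$ it is close to one fixed line, by (5.1). By homotopy lifting, it is spanned by a continuous unit vector field $e(y,r)$ for which $e(\cdot,1)$ is close to a fixed vector. Define
$$\Sigma^\pm=\{y\in\Sigma_0:\ e(y,0)=\pm\nu(y)\}.$$

These sets are compact and disjoint, so separating them creates no further first variation. Hence (5.2) gives (i). It also shows that $W^\pm$ has lower density at least $1/2$ on $Y\cap\Sigma^\pm$, and so (2.6) gives (ii).

**Part 3.** *Each part is a single sheet.* Let $x\in Y$, $r\le1/2$ and $y\in\Sigma_0\cap B(x,r)$. For $s\ge r$, the lines spanned by $e(x,s)$ and $e(y,s)$ make an angle at most $C\sqrt\delta$. The vectors themselves are close at $s=1$, and therefore also at $s=r$.

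Suppose that the label of $y$ is not the sign of $\nu(y)\cdot e(x,r)$. Then $|e(y,s)\cdot e(x,r)|\le1/2$ for some $s\in(0,r)$. For this $s$,
$$\int_{B(y,s)}\big(1-(\nu\cdot e(x,r))^2\big)\,d\sigma\ge cs^m.$$
By Vitali's lemma, such points $y$ have total measure at most $C\delta r^m$. Together with (5.2), this gives
$$\big|\,\|W^\pm\|-\sigma\llcorner\{\pm\nu\cdot e(x,r)>0\}\big|(B(x,r))\le C\delta r^m. \tag{5.3}$$

Suppose now that (iii) fails along a sequence with $\delta,\kappa\to0$. Rescale $B(x,r)$ to the unit ball. The boundaries converge to a member of $\mathcal S(\mathbb R^n)$ with zero tilt. By (5.3) and Corollary 3.2(iii), the limit of $W^\pm$ in the unit ball is zero or one hyperplane of multiplicity one. By (ii), its support contains the origin. Finally, no mass accumulates on the unit sphere, because $\|W^\pm\|\le\sigma$. So (iii) holds far along the sequence, a contradiction. $\square$

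We now combine this with Proposition 4.3 in a good-$\lambda$ argument, in the manner of [CP].

**5.2 Proposition.** *For every $q>1$ there are $\varepsilon,C>0$ such that (5.1) implies, for all $\lambda>0$,*
$$\sigma(Y\cap\{|A|>\lambda\})\le C\int_{B(0,4)}\big(\lambda^{-q}+\Theta_q(H/\lambda)\big)\,d\sigma.$$

*Proof.* Put $L=10\cdot2^{m+2}K_1$. Let $\delta>0$, to be fixed below, and let $\tau\le1$ be given by Proposition 4.3. Apply Lemma 5.1 with $\tau/100$. It suffices to treat $W=W^+$ and $Y^+=Y\cap\Sigma^+$.

Let $O(\lambda)$ be the union of all balls $B(x,s)$ with $x\in Y^+$, $s\le\kappa$ and $\beta(x,s)>\lambda s$. We claim that for $\lambda\ge1/\kappa$,
$$\|W\|(O(L\lambda))\le C_1\delta\,\|W\|(O(\lambda))+\sigma(\{M\mu>c\lambda\}), \tag{5.4}$$
where $C_1$ depends only on $n$.

Let $B(x,s)$ be one of the balls defining $O(L\lambda)$. Choose $r\in[s,\kappa]$ such that $\beta(x,r)>\lambda r$, while $\beta(x,r')\le\lambda r'$ for $2r\le r'\le\kappa$. Then $\lambda r\le\tau/100$, and in particular $50r\le\kappa$.

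Let $c_1$ be a small constant. If $\mu(B(x,100r))>c_1\lambda r^m$, then $B(x,s)\subset\{M\mu>c\lambda\}$. From the remaining balls $B(x,r)$, choose disjoint balls $B(x_j,r_j)$ such that each $B(x,r)$ lies in some $B(x_j,5r_j)$ with $r\le2r_j$.

Rescale $B(x_j,5r_j)$ to the unit ball. By Lemma 5.1, if $c_1$ is small, then Proposition 4.3 applies with $\Lambda=50\lambda r_j$. Thus, off a subset of $B(x_j,5r_j)$ of measure $\delta(5r_j)^m$, we have
$$\beta(y,t)\le10K_1\lambda t\quad\text{for all }t\le5r_j.$$
Every $y\in B(x,s)$ belongs to this exceptional subset, because
$$\beta(y,2s)\ge2^{-m-1}\beta(x,s)>10K_1\lambda\cdot2s.$$
The balls $B(x_j,r_j)$ lie in $O(\lambda)$ and have measure at least $cr_j^m$. This proves (5.4).

Fix $\delta$ so that $C_1\delta=L^{-q}$. Iterating (5.4) and using (2.3) and (2.4), we bound $\|W\|(O(\lambda))$ by the right side of the asserted inequality. For $\lambda\le1/\kappa$ this bound is trivial.

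At almost every $x\in Y^+$, the hypersurface $\Sigma$ is twice differentiable and $W$ has density one. At such a point,
$$\liminf_{r\to0}\beta(x,r)/r\ge c|A(x)|.$$
So almost all of $Y^+\cap\{|A|>\lambda/c\}$ lies in $O(\lambda)$. $\square$

## 6. The Curvature Estimate

We now prove the main result.

**6.1 Theorem.** *Let $q>1$, with $q<7$ if $n\ge8$. If $F$ is tame and superminimizing in $B(0,2R)\subset\mathbb R^n$, then for all $\lambda>0$*
$$\sigma\big(B(0,R)\cap\{|A|>\lambda\}\big)\le C(n,q)\int_{B(0,2R)}\Theta_q\Big(\frac{H+R^{-1}}\lambda\Big)\,d\sigma.$$

*Proof.* We may take $R=1$. Put $g=H+1$ and
$$I(\lambda)=\int_{B(0,2)}\Theta_q(g/\lambda)\,d\sigma.$$
Fix $q'>\max\{q,m\}$. Let $\varepsilon\le\min\{\delta_0,1/4\}$ be such that Proposition 5.2 holds with the exponent $q'$. Fix a dyadic number $r_0\approx1/(100n)$. We may assume $\lambda\ge1/r_0$, since otherwise the assertion is trivial.

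We use only those dyadic cubes that lie in a dyadic cube of side $r_0$ meeting $B(0,1)$. For such a cube $Q$, of side $r$, let $Q^*$ be the concentric ball of radius $4nr$. We call $Q$

- *bad* if $T(x,r)+k(x,r)>2^{-m}\varepsilon$ for some $x\in Q$;
- *heavy* if $\int_{Q^*}g\,d\sigma>\varepsilon'r^{m-1}$.

Here $\varepsilon'$ is still to be chosen. Let $N(r)$ and $N'(r)$ be the numbers of bad and heavy cubes of side $r$.

**Part 1.** *Counting the bad cubes.* We show that
$$r^mN(r)\le C\,I(1/r). \tag{6.1}$$

We claim that a dyadic $\theta$ and then $\varepsilon'$ can be chosen with the following property. If $Q$ has side $r$ and is not heavy, then it has at most $\theta^{q-m}$ bad subcubes of side $\theta r$. If in addition $Q$ is not bad, it has none.

Suppose that for a given $\theta$ this fails with $\varepsilon'\to0$. Rescale $Q$ to unit size and pass to a limit $V\in\mathcal S(Q^*)$. We may assume that the same subcubes are bad along the whole sequence. The closure of each of them contains a point $x$ with $T_V(x,2\theta)\ge4^{-m}\varepsilon$. By Corollary 3.2(ii), $r_V(x)\le C\theta$, with $C$ independent of $\theta$.

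Take an admissible $q_1>q$. By Lemma 3.4, there are at most $C\theta^{q_1-m}$ such subcubes. If $Q$ is not bad, then $r_V\ge1/2$ on $\bar Q$ by Corollary 3.2(i). For small $\theta$ we reach a contradiction in both cases. This proves the claim.

It follows that
$$N(\theta r)\le\theta^{q-m}N(r)+\theta^{-n}N'(r).$$
Since $g=H+1$, we may decrease $\varepsilon'$ so that every bad cube of side greater than $\theta r_0$ is heavy.

By (2.2), the set $\{g\le c/r\}$ contributes at most $\frac12\varepsilon'r^{m-1}$ to $\int_{Q^*}g\,d\sigma$. The balls $Q^*$ of a given size have bounded overlap, so
$$r^mN'(r)\le C\Psi_g(c/r).$$
Iterating the recursion gives
$$r^mN(r)\le C\sum_{j\ge0}\theta^{jq}\,\Psi_g(c\theta^j/r),$$
and (6.1) follows from (2.3).

**Part 2.** *A Whitney decomposition.* Let $r_\lambda$ be the dyadic number in $(\varepsilon/2\lambda,\varepsilon/\lambda]$. Define
$$\rho(x)=\min\big\{r_0,\ \operatorname{dist}(x,Q)+\operatorname{side}Q\ :\ Q\text{ bad},\ \operatorname{side}Q\ge r_\lambda\big\}.$$
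This function is $1$-Lipschitz. By (2.2), (2.4) and (6.1), the parts of $B(0,1)$ where $\rho<4r_\lambda$ or $M\mu>\lambda$ have measure at most $CI(\lambda)$.

Let $X$ be the remaining part of $\Sigma\cap B(0,1)$. For $x\in X$, the definition of $\rho$ gives
$$T(x,r)+k(x,r)\le\varepsilon\quad\text{for }r_\lambda\le r\le\rho(x)/2.$$
Also $k(x,r)\le\lambda r\le\varepsilon$ for $r\le r_\lambda$.

Cover $X$ by balls $B(x_j,R_j)$, with $x_j\in X$ and $R_j=\rho(x_j)/16$, such that the balls $B(x_j,R_j/5)$ are disjoint. The balls $B_j=B(x_j,4R_j)$ then have bounded overlap. After rescaling, each $B_j$ satisfies (5.1), and its set $Y$ contains $X\cap B(x_j,R_j)$. Since $\Theta_{q'}\le\Theta_q$, Proposition 5.2 yields
$$\sigma(X\cap\{|A|>\lambda\})\le CI(\lambda)+C\sum_j(\lambda R_j)^{-q'}\sigma(B_j).$$

The terms with $\rho(x_j)=r_0$ add up to at most $C\lambda^{-q'}\sigma(B(0,2))\le CI(\lambda)$.

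To each other $j$, assign a bad cube that realizes $\rho(x_j)$. A cube of side $r$ is assigned only balls with $R_j\ge r/16$, and only a bounded number of each dyadic size. Since $q'>m$, these contribute at most $C(\lambda r)^{-q'}r^m$. By (6.1), the total is at most
$$C\sum_{r\ge r_\lambda}(\lambda r)^{-q'}I(1/r)\le C\,I(\lambda)\sum_{r\ge r_\lambda}(\lambda r)^{q-q'}\le C\,I(\lambda),$$
where $r$ runs over dyadic numbers. $\square$

**6.2 Corollary.** *Let $p$ be as in (1.2). If $F$ is tame and superminimizing in $B(0,2R)$, then*
$$\int_{B(0,R)}|A|^p\,d\sigma\le C(n,p)\int_{B(0,2R)}(H^p+R^{-p})\,d\sigma. \tag{6.2}$$
*If $F$ is bounded, tame and superminimizing in $\mathbb R^n$, then (1.2) and (1.3) hold.*

*Proof.* Take an admissible $q>p$, multiply the inequality of Theorem 6.1 by $\lambda^{p-1}$, and integrate. For (1.2), let $R\to\infty$. For (1.3), use $\Theta_q(s)\le s$ and let $R\to\infty$. $\square$

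**6.3 Corollary.** *Let $3\le n\le7$, and let $F\subset\mathbb R^n$ be smooth, bounded and superminimizing. Then the Betti numbers of $\partial F$ satisfy*
$$\sum_ib_i(\partial F)\le C(n)\int_{\partial F}H^{n-1}\,d\sigma.$$

*Proof.* The left side is at most $C\int|\det A|\,d\sigma$ by the theorem of Chern and Lashof [CL]. Apply (1.2) with $p=n-1$. $\square$

**6.4 Corollary.** *Let $u$ be the solution of the least gradient obstacle problem constructed in [ZZ], for an obstacle $\psi\in C^\infty(\Omega)$. Let $A$ be the second fundamental form of its level sets. If $p$ is as in (1.2) and $B(x,2R)\subset\Omega$, then*
$$\int_{B(x,R)}|A|^p\,d\|\nabla u\|\le CR^{-p}\|\nabla u\|(B(x,2R))+C\int_{B(x,2R)\cap\{u=\psi,\ \nabla\psi\ne0\}}\Big|\operatorname{div}\frac{\nabla\psi}{|\nabla\psi|}\Big|^p|\nabla\psi|\,dy.$$

*Proof.* For almost every $t$, the set $\{u\ge t\}$ minimizes perimeter subject to containing the smooth obstacle $\{\psi>t\}$. It is therefore tame and superminimizing. Its mean curvature vanishes off the obstacle, and equals that of the obstacle almost everywhere on the contact set. Integrate (6.2) in $t$, using the co-area formula. $\square$

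## 7. Arbitrary Superminimizing Sets

We now drop the assumption of tameness. Since we may replace $F$ by its intersection with a ball, it is enough to consider bounded sets. The approximating sets below come from the theory of variational mean curvature [BGT]. The sliding argument is of the kind used in [CC]. For convex bodies, a result of this type is in [AH].

**7.1 Theorem.** *Let $F$ be bounded and superminimizing in $\mathbb R^n$. Then there are tame superminimizing sets $F_\lambda\subset F$, with $0\le H\le\lambda$, such that*
$$\mathcal H^{n-1}(\partial F_\lambda\,\Delta\,\partial^*F)\to0\quad\text{as }\lambda\to\infty.$$

*Proof.* Let $F_\lambda$ be the largest minimizer of $P(G)-\lambda|G|$ among $G\subset F$. Since $P(G\cap F)\le P(G)$ for every bounded $G$, we have
$$P(F_\lambda)\le P(G)+\lambda|F_\lambda\setminus G|. \tag{7.1}$$
So $F_\lambda$ is tame and superminimizing, and $0\le H\le\lambda$. Comparison with $F$ gives
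$$P(F_\lambda)+\lambda|F\setminus F_\lambda|\le P(F). \tag{7.2}$$
Moreover, $F_\lambda$ contains each ball $B\subset F$ of radius at least $n/\lambda$, because
$$P(F_\lambda\cup B)-P(F_\lambda)\le P(B)-P(F_\lambda\cap B)\le\lambda|B\setminus F_\lambda|.$$

Let $J$ be the set of points of $\partial F$ that lie on the boundary of a ball contained in $F$. Each of them belongs to $\partial F_\lambda$ for large $\lambda$. In view of (7.2), it suffices to show that $\sigma(\partial^*F\setminus J)=0$. By the differentiation theorem, this will follow if $J$ has positive lower $\sigma$-density at every point of $\partial^*F$.

Let $0\in\partial^*F$ and $\nu(0)=e_n$, and let $\varepsilon$ be small. Magnify by any sufficiently large factor, and then take $\lambda$ large. By (2.2), the set $F_\lambda$ contains $B(0,10)\cap\{x_n<-\varepsilon\}$, and $\partial F_\lambda$ meets $B(0,\varepsilon)$.

For $y\in\bar B'(0,1/10)$, raise the unit ball centered at $(y,-2)$ until it first touches $\partial F_\lambda$. Let $Z_\lambda\subset B(0,2)$ be the compact set of all contact points. At a point $x\in Z_\lambda$, the tangent cones contain a half-space and so are flat. Also $\nu(x)\cdot e_n\ge1/2$ and $y=\pi(x-\nu(x))$.

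Almost everywhere on $Z_\lambda$, the principal curvatures are at most $1$ and have nonnegative sum. Hence they are bounded. Since $\nu\in W^{1,p}$ with $p>m$ near $Z_\lambda$, the area formula gives $\mathcal H^m(Z_\lambda)\ge c$. The points vertically below a contact point have been swept out by the ball, so $\pi$ is injective on $Z_\lambda$. Therefore $|\pi(Z_\lambda)|\ge c$.

A Hausdorff limit $Z$ of the sets $Z_\lambda$ also satisfies $|\pi(Z)|\ge c$. By (2.2), $Z\subset J$, and $J$ lies in the measure-theoretic boundary of $F$. Thus $\sigma(J\cap\bar B(0,2))\ge c$, as required. $\square$

**7.2 Corollary.** *The reduced boundary of a superminimizing set is covered, up to an $\mathcal H^{n-1}$-null set, by countably many $C^2$ hypersurfaces. Its approximate second fundamental form $A$ has nonnegative trace. If the set is bounded and superminimizing in $\mathbb R^n$, then (1.2) and (1.3) hold with $\int H^p$ replaced by $\liminf_{\lambda\to\infty}\int_{\partial F_\lambda}H^p$, where $p=1$ in (1.3).*

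*Proof.* Graphs of class $W^{2,p}$ are $C^2$ rectifiable, and approximate second fundamental forms agree almost everywhere on intersections. Apply Theorem 7.1 and Corollary 6.2. $\square$

We next take up the maximum principle. Simon's theorem [Si], in the form quoted in [ZZ, Theorem 3.1], states that the boundaries of two nested area-minimizing sets agree near any common point. We reduce to it by inserting a minimizer between the given sets, a device also used in [I].

**7.3 Theorem.** *Let $E$ be subminimizing and $F$ superminimizing in $U$, with $E\subset F$. Then, near each of its points, $\partial E\cap\partial F\cap U$ is the boundary of an area-minimizing set. In particular, if it is compact, then it is empty.*

*Proof.* Let $B\subset\subset U$ be a ball centered at a contact point $x$. Let $G$ minimize perimeter among the sets that lie between $E$ and $F$ and equal $E$ outside $B$. Replacing a competitor $G'$ by $(G'\cup E)\cap F$ does not increase its perimeter. So $G$ is area-minimizing in $B$. Clearly $\partial E\cap\partial F\cap B\subset\partial G$.

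By the monotonicity formula, $\partial G\cap B$ is locally connected. Let $K$ be its component containing $x$. We show that $K\subset\partial F$. The inclusion $K\subset\partial E$ then follows by taking complements.

If $K\not\subset\partial F$, there is a small ball $D$, centered at a regular point of $K$, whose closure lies in the interior of $F\cap B$. We may assume that $\partial G$ is smooth near $\bar D$ and meets $\partial D$ transversally. Let $G_1$ minimize perimeter among the sets that lie between $G\cup D$ and $F$ and equal $G$ outside $B$. Then $G_1$ is superminimizing in $B$ and area-minimizing in $B\setminus\bar D$. Also $x\in\partial G_1$.

By Simon's theorem, $\partial G_1$ contains the component of $K\setminus\bar D$ through $x$. Hence it contains a point of $K\cap\partial D$. Let $G_2$ be a blow-up of $G_1$ at that point. In suitable coordinates, the complement of $G_2$ lies in a wedge $\{x_n\ge c|x_1|\}$. By (2.2), this complement has positive measure in every ball about $0$. Put
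$$w=x_n-\delta-x_1^2+\tfrac1n(x_2^2+\dots+x_m^2).$$
In a small ball $B(0,s)$ we have $\operatorname{div}(\nabla w/|\nabla w|)<0$. For small $\delta>0$, the set $Z=B(0,s)\cap\{w<0\}\setminus G_2$ has positive measure and is compactly contained in $B(0,s)$. The Gauss–Green theorem gives
$$P(G_2\cup Z,B(0,s))-P(G_2,B(0,s))\le\int_Z\operatorname{div}\frac{\nabla w}{|\nabla w|}<0.$$
This contradicts the superminimality of $G_2$.

The last assertion holds because no nonzero stationary varifold in $\mathbb R^n$ has compact support. $\square$

Thus the hypothesis in [ZZ, Theorem 3.3], that $E$ lie in the closure of its interior, can be omitted.

## 8. Cones and Foams

We conclude with examples that mark the limits of the theory.

**8.1 Proposition.** *For bounded tame superminimizing sets, (1.2) fails when $n\ge8$ and $p\ge7$. It also fails for $p=1$ in every dimension $n\ge3$.*

*Proof.* Let $F$ be the intersection of $B(0,1)\subset\mathbb R^8$ with one side of the Simons cone, which is area-minimizing [BDG]. For large $\lambda$, balls in $F$ of radius $8/\lambda$ cover $F\cap\{1/4<|x|<3/4\}$. So $G=F_\lambda$ agrees with $F$ there. By the minimality of the cone, $G$ then agrees with $F$ in $B(0,1/2)$ as well. Thus $H\le\lambda$ on $\partial G$, while $\int|A|^p=\infty$ for $p\ge7$.

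For $n>8$, let $F'$ be the product of $G$ with a ball of radius $R$ in $\mathbb R^{n-8}$, and consider $F'_{\lambda+1}$. It satisfies $\int H^p\le CR^{n-8}$. Applying (7.1) to its eight-dimensional slices and using (7.2), we find
$$|F'\setminus F'_{\lambda+1}|\le CR^{n-9}.$$
So, as $R\to\infty$, it converges to $G\times\mathbb R^{n-8}$ over most unit cubes of $\mathbb R^{n-8}$. The convergence is in $C^1$ near regular points. By lower semicontinuity, $R^{8-n}\int|A|^p\to\infty$.

For $p=1$, take a smooth periodic function $\varphi$ on $\mathbb R^m$ with $\Delta\varphi\ge-1/2$, such that the mean $N$ of $|D^2\varphi|$ is large. A mollified Green's function of the torus will do. Take disjoint small coordinate patches covering half of the unit sphere. In each, put $u=t^2\chi(y)\varphi(y/t)$, where $\chi$ is a cutoff function equal to $1$ on most of the patch.

As $t\to0$, the radial graph of $1-u$ has $A=\mathrm{Id}+D^2u+o(1)$. If the patches are small enough, this graph is mean convex. Its dilates then foliate the exterior by mean convex hypersurfaces, so it bounds a superminimizing set. Here $\int H$ stays bounded, while $\int|A|\ge cN-C$. $\square$

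**Remark.** Superminimality cannot be weakened to $H\ge0$ in (6.2). Small copies of a triply periodic minimal surface, multiplied by $\mathbb R^{n-3}$, violate that inequality.

Call a compact set $K$ *strict* if $P(G)>P(K)$ for every bounded $G\supset K$ with $|G\setminus K|>0$. Closed balls are strict.

**8.2 Lemma.** *Let $K$ be strict and $a\notin K$. There is $r>0$ such that $K\cup L$ is strict for every strict $L\subset B(a,r)$.*

*Proof.* Let $G$ minimize perimeter among bounded sets containing $K\cup L$. Then $G$ lies in a fixed ball, and $P(G)\le P(K)+Cr^m$. By compactness, $|G\setminus K|\to0$ as $r\to0$, uniformly in $L$.

Put $d=\operatorname{dist}(a,K)$. The set $G$ is area-minimizing off $K\cup\bar B(a,r)$. So, for small $r$, the density estimate shows that $G$ misses the annulus $\{d/4<|x-a|<d/2\}$. Hence $G$ splits into a part containing $K$ and a part containing $L$. By strictness, $G=K\cup L$. $\square$

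**Consequences:**

1. *Tangent cones need not exist.* Let $K=\bar B(e_1,1/2)$, and let $\theta$ be small. By Lemma 8.2 and induction, the sets $\bigcup_{j=0}^i\theta^jK$ are strict. So $\bigcup_{j\ge0}\theta^jK$ is superminimizing. Its blow-ups at $0$ are the dilates of $\bigcup_{j\in\mathbb Z}\theta^jK$, and none of these is a cone.

2. *Foams exist in every dimension.* Let $O$ be a bounded open set. Run through a dense sequence in $O$, and add a sufficiently small ball at each point not yet covered. The union $F$ is superminimizing, is dense in $O$, and has arbitrarily small measure. Its boundary has positive Lebesgue measure, and $F$ is not the region under a continuous graph near any point of $\partial F\cap O$. This extends [ZZ, Proposition 7.2] beyond the plane. It also shows that Theorem 7.1 cannot be improved to regularity in a neighborhood of almost every boundary point.

Two questions are not settled here. One is whether the right side in Corollary 7.2 can be replaced by the $L^p$ norm of the generalized mean curvature of $F$ itself, when this exists. The other is the correct endpoint statement at $p=7$ for $n\ge8$.

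## References

[Al] W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972).

[AH] D. Azagra and P. Hajłasz, *Lusin-type properties of convex functions and convex bodies*, J. Geom. Anal. 31 (2021).

[BGT] E. Barozzi, E. Gonzalez and I. Tamanini, *The mean curvature of a set of finite perimeter*, Proc. Amer. Math. Soc. 99 (1987).

[BG] L. Boccardo and T. Gallouët, *Non-linear elliptic and parabolic equations involving measure data*, J. Funct. Anal. 87 (1989).

[BDG] E. Bombieri, E. De Giorgi and E. Giusti, *Minimal cones and the Bernstein problem*, Invent. Math. 7 (1969).

[Br] K. Brakke, *The Motion of a Surface by Its Mean Curvature*, Princeton Univ. Press, 1978.

[CC] L. Caffarelli and A. Córdoba, *An elementary regularity theory of minimal surfaces*, Differential Integral Equations 6 (1993).

[CP] L. Caffarelli and I. Peral, *On $W^{1,p}$ estimates for elliptic equations in divergence form*, Comm. Pure Appl. Math. 51 (1998).

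[CN] J. Cheeger and A. Naber, *Quantitative stratification and the regularity of harmonic maps and minimal currents*, Comm. Pure Appl. Math. 66 (2013).

[CL] S. S. Chern and R. Lashof, *On the total curvature of immersed manifolds II*, Michigan Math. J. 5 (1958).

[HI] G. Huisken and T. Ilmanen, *The inverse mean curvature flow and the Riemannian Penrose inequality*, J. Differential Geom. 59 (2001).

[I] T. Ilmanen, *A strong maximum principle for singular minimal hypersurfaces*, Calc. Var. 4 (1996).

[Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge Univ. Press, 2012.

[Me1] U. Menne, *A Sobolev Poincaré type inequality for integral varifolds*, Calc. Var. 38 (2010).

[Me2] U. Menne, *Second order rectifiability of integral varifolds of locally bounded first variation*, J. Geom. Anal. 23 (2013).

[NV] A. Naber and D. Valtorta, *The singular structure and regularity of stationary varifolds*, J. Eur. Math. Soc. 22 (2020).

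[Sc] R. Schätzle, *Quadratic tilt-excess decay and strong maximum principle for varifolds*, Ann. Sc. Norm. Super. Pisa (5) 3 (2004).

[Si] L. Simon, *A strict maximum principle for area minimizing hypersurfaces*, J. Differential Geom. 26 (1987).

[St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton Univ. Press, 1970.

[Wh1] B. White, *The size of the singular set in mean curvature flow of mean-convex sets*, J. Amer. Math. Soc. 13 (2000).

[Wh2] B. White, *Currents and flat chains associated to varifolds, with an application to mean curvature flow*, Duke Math. J. 148 (2009).

[Wi] N. Wickramasekera, *A general regularity theory for stable codimension 1 integral varifolds*, Ann. of Math. 179 (2014).

[ZZ] W. P. Ziemer and K. Zumbrun, *The obstacle problem for functions of least gradient*, Math. Bohem. 124 (1999).
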